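\documentclass[10pt]{amsart}
\usepackage[text={475pt,660pt},centering]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\a}{\mathbf{a}}
\renewcommand{\b}{\mathbf{b}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\indc}{\mathbf{1}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\W}{\mathcal{W}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}

\title{The parallel spin wave in the whole ordered phase of the Villain and XY models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

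\maketitle

\begin{abstract}
We consider the Villain and XY models on $\Zd$, $d\ge 3$, at any inverse temperature for which the spontaneous magnetisation $m$ is positive. We prove that $\langle \sin\theta_0\sin\theta_x\rangle$ is asymptotic to a multiple of $|x|^{2-d}$ and that
$$
\langle \cos\theta_0\cos\theta_x\rangle-m^2=(1+o(1))\,\frac{\langle \sin\theta_0\sin\theta_x\rangle^2}{2m^2}.
$$
This gives the conjectured decay $|x|^{-2(d-2)}$ of the parallel correlation, with its constant, in every dimension $d\geq3$ and with no low temperature assumption. For the Villain model, the previous upper bound, due to Dario and Wu, was $(\ln|x|)^{\kappa}|x|^{1-d}$ at low temperature.

The proof expresses the parallel correlation as the second moment of a connection probability in a system of random trails. Given the arcs covered by the open trails, the connection probability is exactly a hitting probability of a random walk on an Eulerian digraph. We then homogenize this walk.
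\end{abstract}

\section{Introduction}

Let $d\geq3$ and $\beta>0$. The Villain and XY models are systems of unit spins $S_y=(\cos\theta_y,\sin\theta_y)$, $y\in\Zd$, with respective edge weights
\[
v(\theta)=\sum_{n\in\Z}e^{-n^2/2\beta}e^{in\theta}\ \propto\ \sum_{k\in\Z}e^{-\frac\beta2(\theta+2\pi k)^2}
\qquad\text{and}\qquad v(\theta)=e^{\beta\cos\theta}.
\]
In the box $\Lambda=\{-M,\dots,M\}^d$, we fix $\theta=0$ outside $\Lambda$ and consider the probability measure
\[
\mu_M(d\theta)=\frac1Z\prod_{yz}v(\theta_y-\theta_z)\prod_{y\in\Lambda}\frac{d\theta_y}{2\pi},
\]
where the first product is over the edges meeting $\Lambda$. As $M\to\infty$, these measures converge to a translation invariant Gibbs measure $\mu$, whose expectation is written $\langle\cdot\rangle$. The magnetisation $m=\langle\cos\theta_0\rangle$ is positive for all $\beta$ above a finite threshold $\beta_c$ \cite{FSS,FS}. We are interested in the \emph{transversal} and \emph{parallel} correlations
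\[
T(x)=\langle\sin\theta_0\sin\theta_x\rangle,\qquad L(x)=\langle\cos\theta_0\cos\theta_x\rangle-m^2 .
\]

Spin wave theory predicts that, when $m>0$, the angle $\theta$ behaves at large distances like a Gaussian free field with covariance $G/\Upsilon$, where $G$ is the lattice Green's function and $\Upsilon$ is a constant. For such a field, $T=m^2\sinh(G/\Upsilon)$ and $L=m^2(\cosh(G/\Upsilon)-1)$. One therefore expects $L$ to decay like $|x|^{-2(d-2)}$.

A lower bound on $L$ in terms of $T$ is provided by the inequality $T^2\le L(L+2m^2)$ of Dunlop and Newman \cite{DN}. Upper bounds are harder. For the XY model, the work of Bricmont, Fontaine, Lebowitz, Lieb and Spencer \cite{BFLLS} gives $L(x)\le C|x|^{2-d}$, and Balaban and O'Carroll \cite{BO} gained a positive power of $|x|$ at low temperature. The strongest results known to us concern the Villain model.

\begin{theorem}[Dario and Wu \cite{DW1,DW2}]\label{t.DW}
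For the Villain model with $d\ge3$ and $\beta\ge\beta_0(d)$, there are constants $c_0,c,C,\epsilon>0$ such that, for $x\neq0$,
\[
T(x)=\frac{c_0}{|x|^{d-2}}+O\Big(\frac1{|x|^{d-2+\epsilon}}\Big),\qquad
\frac{c}{|x|^{2(d-2)}}\le L(x)\le \frac{C(\ln(1+|x|))^{4d+10}}{|x|^{d-1}} .
\]
\end{theorem}

This upper bound misses the conjecture by a logarithmic factor when $d=3$ and by a power when $d\ge4$. We prove the full prediction, throughout the ordered phase and for both models.

\begin{theorem}\label{t.main}
Consider the Villain or the XY model in dimension $d\ge3$, at any $\beta$ such that $m>0$. There exists $\Upsilon\in(0,\infty)$ such that, as $|x|\to\infty$,
\begin{equation}\label{e.main}
T(x)=(1+o(1))\,\frac{m^2}{\Upsilon}\,G(x),\qquad L(x)=(1+o(1))\,\frac{m^2}{2\Upsilon^2}\,G(x)^2 .
\end{equation}
Moreover, there are $c,C\in(0,\infty)$, depending on $d$ and $\beta$, such that for every $x\ne0$,
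\begin{equation}\label{e.twosided}
\frac{c}{|x|^{2(d-2)}}\le L(x)\le\frac{C}{|x|^{2(d-2)}} .
\end{equation}
\end{theorem}

\begin{remark}
We add three comments.
\begin{itemize}
\item We get $L/T^2\to1/(2m^2)$, so the Dunlop--Newman inequality is asymptotically an equality. The parallel susceptibility $\sum_xL(x)$ is finite if and only if $d\ge5$.
\item The proof gives no rate in \eqref{e.main}. In particular, it does not recover the low temperature error term for $T$ in Theorem~\ref{t.DW}.
\item The argument uses the Abelian symmetry, and does not cover $O(N)$ models with $N\ge3$.
\end{itemize}
\end{remark}

\subsection{Proof strategy and organisation}

The proofs in \cite{DW1,DW2} start from a cluster expansion, which requires $\beta$ to be large. We follow another route, and use no result of these papers.

Section~\ref{s.prelim} recalls Ginibre's duplication \cite{Gi} and its consequences. In Section~\ref{s.rep}, we expand two copies of the model into oriented trails, with a source at $0$ and a sink at $x$. For the XY model, this is a version of the double current representation of van Engelenburg and Lis \cite{vEL}. Up to constants, $L+T$ and $L$ are the first and second moments of a conditional probability that the trail from $0$ ends at $x$. The underlying Hilbert space identity is related to the proof by Regev and Stephens-Davidowitz \cite{RS} of an inequality for lattice Gaussians.

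The key step is to condition on the digraph $\omega$ formed by the \emph{open} trails only. The probability $h(y)$ that an open trail through $y$ ends at $x$ is then exactly harmonic for the random walk on $\omega$. This fact is a relative of the BEST theorem on Eulerian circuits \cite{BEST}. It reduces Theorem~\ref{t.main} to the statement that $h(0)/G(x)$ converges in $L^2$ to a constant.

Section~\ref{s.geom} shows that $\omega$ is well connected as soon as $m>0$. Holes are controlled by Gaussian domination \cite{FSS} and a renormalisation scheme taken from R\'ath \cite{Rath}. Local uniqueness follows from a sprinkling argument adapted from Benjamini and Tassion \cite{BT}. In Section~\ref{s.hom}, we homogenize the walk. It is degenerate and has a divergence-free drift, which we handle with a stream tensor as in \cite{KT,Toth}. We use Moser iteration with random weights, in the spirit of \cite{ADS}, and two-scale convergence in the mean \cite{BMW}. Section~\ref{s.lower} completes the lower bound, and two technical proofs are placed in the appendices.

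\section{Preliminaries}\label{s.prelim}

\subsection{General notation}

We assume throughout that $m>0$. Constants $c,C$ depend only on $d$ and $\beta$. We write $B_r(y)$ for the $\ell^\infty$ ball of radius $r$ around $y$, and $\tau_y$ for the translation by $y$. For an oriented edge $e=(y,z)$, we set
\[
\nabla u(e)=u(z)-u(y),\qquad \bar u(e)=\tfrac12(u(y)+u(z)).
\]
For a $1$-form $g$, we set $g_i(y)=g(y,y+e_i)$ and $\dv g(y)=\sum_{z\sim y}g(y,z)$, and $\di g$ is its circulation around plaquettes. The $\ell^2$ product on vertices, edges or plaquettes is written $(\cdot,\cdot)$.

The Green's function solves $-\Delta G=\delta_0$. It satisfies $|\nabla G(y)|\le C(1+|y|)^{1-d}$ and is asymptotic to the Newtonian kernel $\Gamma$, the decaying solution of $-\Delta\Gamma=\delta_0$ in $\R^d$.

\subsection{Duplication}

\begin{lemma}\label{l.dup}
There are entire functions $P_c$ with nonnegative Taylor coefficients such that
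\begin{equation}\label{e.dup}
v(s+t)v(s-t)=\sum_cP_c(\cos s)P_c(\cos t)=\sum_{j\in\Z}\sum_{N\ge0}p(j,N)\,e^{ijs}\cos^Nt ,
\end{equation}
and such that each power $z^N$ occurs in exactly one of them, denoted by $P_{c(N)}$. The coefficients $p(j,N)$ are nonnegative and $\sum p(j,N)A^{|j|+N}<\infty$ for every $A>0$. Finally, $p(j,N)>0$ if and only if $j\equiv N \pmod 2$ and, in the XY case, $|j|\le N$.
\end{lemma}

\begin{proof}
For the XY model, take $P_c(z)=((2\beta)^c/c!)^{1/2}z^c$ for $c\geq 0$. For the Villain model, multiplying the two Fourier series gives \eqref{e.dup} with $c\in\{0,1\}$ and $P_c(\cos t)=\sum_{k\equiv c\,(2)}e^{-k^2/4\beta}e^{ikt}$. With $r=e^{-1/\beta}$, Jacobi's product formulae show that, up to positive constants,
\[
P_0(z)=\prod_{n\ge1}\big((1-r^{2n-1})^2+4r^{2n-1}z^2\big),\qquad P_1(z)=z\prod_{n\ge1}\big((1-r^{2n})^2+4r^{2n}z^2\big).
\]
In both cases, $p(j,N)$ is the coefficient of $z^N$ in $P_{c(N)}$ times the $j$-th Fourier coefficient of $P_{c(N)}(\cos s)$. All the claims follow.
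\end{proof}

Take independent samples $\theta,\theta'$ in a finite set $\Lambda$, with boundary conditions $\eta$ and $0$. Write $\theta=\phi+\psi$ and $\theta'=\phi-\psi$, with $\phi=\psi=\eta/2$ outside $\Lambda$. The map $(\phi,\psi)\mapsto(\theta,\theta')$ preserves the Haar measure, so \eqref{e.dup} gives
\begin{equation}\label{e.psd}
\langle f(\phi)g(\psi)\rangle=\frac1{ZZ'}\sum_{\mathbf c}I_{\mathbf c}(f)I_{\mathbf c}(g),\qquad I_{\mathbf c}(f)=\int f(\psi)\prod_eP_{c_e}(\cos\nabla\psi(e))\prod_{y\in\Lambda}\frac{d\psi_y}{2\pi}.
\end{equation}
On real functions, this is a positive semidefinite bilinear form.

The next lemma is classical for the XY model \cite{MMP,BFL}. We give the proof in order to cover both models. Let $m_\ell=\mu_\ell(\cos\theta_0)$.

\begin{lemma}\label{l.state}
For every boundary condition $\eta$ and every $\rho\in\Z^\Lambda$,
\begin{equation}\label{e.MMP}
|\mu^\eta_\Lambda(e^{i\rho\cdot\theta})|\le\mu^0_\Lambda(e^{i\rho\cdot\theta}).
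\end{equation}
The limit $\mu$ exists, is invariant under the symmetries of $\Zd$ and is tail trivial. It is the only Gibbs measure $\nu$ with $\nu(\cos\theta_y)=m$ for all $y$.
\end{lemma}

\begin{proof}
For any $t\in\R$, we have $\cos(\rho\cdot\theta')-\cos(\rho\cdot\theta-2t)=2\sin(\rho\cdot\phi-t)\sin(\rho\cdot\psi-t)$. So \eqref{e.MMP} follows from \eqref{e.psd}. Hence $\mu^0_\Lambda(e^{i\rho\cdot\theta})$ decreases with $\Lambda$ to a limit $W(\rho)\geq0$, which defines $\mu$ and shows its invariance. Every Gibbs measure $\nu$ satisfies $|\nu(e^{i\rho\cdot\theta})|\le W(\rho)$. Thus $\mu$ is extremal, that is, tail trivial.

Applying the Cauchy--Schwarz inequality to \eqref{e.psd} with $\eta=0$ gives $W(\rho)^2W(\rho')^2\le W(\rho+\rho')W(\rho-\rho')$. Since $W\le1$ and $W(\pm\delta_y)=m>0$, it follows that $W>0$ everywhere.

Now let $\nu$ be as in the statement, sample $\eta$ from $\nu$ and let $\Lambda\uparrow\Zd$. The mean of $2\sin\phi_y\sin\psi_y=\cos\theta'_y-\cos\theta_y$ tends to $0$. By the Cauchy--Schwarz inequality, so does the mean of
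\[
2i\sin\phi_y\,e^{i(\psi_y+2\rho\cdot\psi)}=(e^{i\theta_y}-e^{-i\theta_y'})e^{i\rho\cdot(\theta-\theta')} .
\]
This says that $\nu(e^{i\rho\cdot\theta})/W(\rho)$ is unchanged when $\delta_y$ is added to $\rho$. The ratio is thus identically $1$.
\end{proof}

We will use tail triviality in its standard equivalent form. If $f$ is bounded and local, then $\langle fF\rangle-\langle f\rangle\langle F\rangle\to0$ as $r\to\infty$, uniformly over the functions $|F|\le1$ of the spins outside $B_r(0)$. The same holds for $\mu\otimes\mu$.

\subsection{Gaussian domination}

\begin{proposition}\label{p.GD}
For every finitely supported $F:\Zd\to\R^2$,
\[
\Big\langle\exp\Big(\sum_yF_y\cdot(S_y-\langle S_y\rangle)\Big)\Big\rangle\le\exp\Big(C\sum_{y,z}G(y-z)F_y\cdot F_z\Big).
\]
\end{proposition}

For the XY model, this goes back to \cite{FSS}. For Villain-type interactions, an infrared bound on the two-point function on the torus was proved by Han \cite{Han}. We need the exponential form in the state $\mu$, and prove it in Appendix~\ref{a.GD}.

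\section{Representation of the parallel correlation function}\label{s.rep}

\subsection{The trail measure}

Fix $x\ne0$ and a box $\Lambda=B_M(0)$ containing $x$. A \emph{configuration} $\xi$ consists of the following data on the edges meeting $\Lambda$.
\begin{itemize}
\item An integer-valued $1$-form $j$ with $\dv j=\delta_0-\delta_x$ in $\Lambda$.
\item On each edge $e$, a number $N_e\geq0$ of labelled parallel arcs, each with an orientation. We add a dangling arc entering $0$ and a dangling arc leaving $x$. Each $y\in\Lambda$ must then have the same number $n_y$ of incoming and outgoing arcs.
\item At each $y\in\Lambda$, a bijection from the incoming to the outgoing arcs. We call each of its $n_y$ pairs a \emph{pass}.
\end{itemize}
Let $\P_M$ be the probability measure proportional to the weight
\begin{equation}\label{e.weight}
\prod_ep(j_e,N_e)2^{-N_e}\prod_{y\in\Lambda}\frac1{n_y!}.
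\end{equation}

The bijections split the arcs into \emph{trails}. A trail is either \emph{closed} (a cycle) or \emph{open}. An open trail starts outside $\Lambda$ or with the dangling arc at $0$, and it ends outside $\Lambda$ or with the dangling arc at $x$. We write $\{0\to x\}$ for the event that one trail contains both dangling arcs.

Set $\mathbf c=(c(N_e))_e$, and define
\[
\alpha_M=\mu_M(e^{i(\theta_0-\theta_x)}),\qquad m_{0,x}=\mu_M(\cos\theta_0)\mu_M(\cos\theta_x),\qquad L_M=\mu_M(\cos\theta_0\cos\theta_x)-m_{0,x}.
\]

\begin{proposition}\label{p.moments}
The total weight is $Z^2\alpha_M$. With $\Pi=\P_M[0\to x\mid\mathbf c]$, we have
\[
\alpha_M-m_{0,x}=\alpha_M\E_M[\Pi],\qquad 2L_M=\alpha_M\E_M[\Pi^2].
\]
In particular, $\alpha_M\ge m^2$.
\end{proposition}

\begin{proof}
Let $A^\pm_{\mathbf c}=I_{\mathbf c}(e^{i(\psi_0\pm\psi_x)})$ and $\alpha_M'=\mu_M(e^{i(\theta_0+\theta_x)})$. Apply \eqref{e.psd} with $\eta=0$ to the observables $e^{i(\theta_0\mp\theta_x)}$ and $e^{i(\theta_0+\theta_x')}$. This gives
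\[
Z^2\alpha_M=\sum_{\mathbf c}(A^-_{\mathbf c})^2,\qquad Z^2\alpha_M'=\sum_{\mathbf c}(A^+_{\mathbf c})^2,\qquad Z^2m_{0,x}=\sum_{\mathbf c}A^+_{\mathbf c}A^-_{\mathbf c}.
\]
In $(A^-_{\mathbf c})^2$, expand the first factor in Fourier series, which produces $j$. Expand the second in powers of $\cos t=\frac12(e^{it}+e^{-it})$, which produces the arcs. There are $n_y!$ bijections at $y$, so $(A^-_{\mathbf c})^2$ is the weight of the configurations with a given $\mathbf c$.

In the same way, $A^+_{\mathbf c}$ counts the systems of paired arcs in which both dangling arcs are incoming. Reversing the trail that contains the dangling arc at $x$ is a weight-preserving bijection from these systems onto those counted by $A^-_{\mathbf c}$ in which $0\not\to x$. Hence $A^+_{\mathbf c}=(1-\Pi)A^-_{\mathbf c}$, and
\[
m_{0,x}=\alpha_M\E_M[1-\Pi],\qquad \alpha'_M=\alpha_M\E_M[(1-\Pi)^2].
\]
We conclude using $2L_M=\alpha_M+\alpha_M'-2m_{0,x}$.
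\end{proof}

\subsection{The exit distribution of the open trails}

An arc is \emph{open} if it belongs to an open trail. Let $\omega(y,z)$ be the number of open arcs from $y$ to $z$, and let $V$ be the set of vertices of $\Lambda$ visited by an open trail. We set
\[
\a(y,z)=\tfrac12(\omega(y,z)+\omega(z,y)),\qquad\b(y,z)=\omega(y,z)-\omega(z,y),
\]
so that $\dv\b=\delta_0-\delta_x$ in $\Lambda$. For a function $u$, we set
\[
\mathcal Lu(y)=\sum_z\omega(y,z)(u(z)-u(y)),\qquad Du(y)=\Big(\sum_z\omega(y,z)(u(z)-u(y))^2\Big)^{1/2}.
\]
Let $\mathcal F$ be the $\sigma$-algebra generated by $j$, the oriented arcs and the set of open arcs.

\begin{proposition}\label{p.harm}
Given $\mathcal F$, the probability that an open arc with head $y\in V$ belongs to the trail ending at $x$ depends only on $y$. Call it $h(y)$, and set $h=0$ outside $V$. Then $h(0)=\P_M[0\to x\mid\mathcal F]$, and
\begin{equation}\label{e.harm}
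-\mathcal Lh=(1-h(x))\,\delta_x\ \text{ in }\Lambda,\qquad\sum_yD(h\wedge t)(y)^2\le3t\ \text{ for all }t\in(0,1].
\end{equation}
\end{proposition}

\begin{proof}
The weight \eqref{e.weight} does not depend on the bijections. Given $\mathcal F$, the pairing of the open arcs is therefore uniform among their pairings with no closed trail.

Take two open arcs with head $y$. If they lie on the same trail, they lead to the same end. If they lie on different trails, exchange their successors. No closed trail is created, the two arcs still lie on different trails, and the ends to which they lead are exchanged. This map is an involution, which proves the first claim. The formula for $h(0)$ is the case of the dangling arc at $0$.

The trail ending at $x$ uses as many arcs into $y$ as arcs out of $y$. Taking conditional expectations gives
\[
\Big(\sum_z\omega(y,z)+\indc_{y=x}\Big)h(y)=\sum_z\omega(y,z)h(z)+\indc_{y=x},
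\]
which is the equation in \eqref{e.harm}.

Let $u=h\wedge t$. By concavity, $\mathcal Lu\le0$ in $\Lambda$. Any $f$ vanishing outside $\Lambda$ satisfies $\sum_{y\in\Zd}\mathcal Lf(y)=f(x)-f(0)$. Therefore
\[
-\sum_{y\in\Lambda}\mathcal Lu(y)\le h(0)+\sum_{y\notin\Lambda}\sum_z\omega(y,z)h(z)=1,
\]
where the equality says that the trail ending at $x$ has exactly one first arc. Summing the identity $(Du)^2=\mathcal L(u^2)-2u\mathcal Lu$ over $\Zd$ gives $\sum(Du)^2\le t^2+2t\le 3t$.
\end{proof}

\subsection{Observables of the trails in terms of spins}

Let $\langle\cdot\rangle_M$ denote the expectation under $\mu_M\otimes\mu_M$, and let $O=\alpha_M^{-1}e^{i(\theta_0-\theta_x)}$. Then $\langle O\rangle_M=1$ and $|O|\le m^{-2}$.

Let $k_e$ be the net number of arcs along $e$. Let $\Xi$ be a function of $j$ and of the oriented arcs on a finite set $F$ of edges. Resumming the expansion on the other edges gives
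\begin{equation}\label{e.local}
\E_M[\Xi]=\langle Of_\Xi\rangle_M,\qquad f_\Xi=\sum\Xi\prod_{e\in F}\frac{p(j_e,N_e)2^{-N_e}e^{ij_e\nabla\phi(e)+ik_e\nabla\psi(e)}}{v(\nabla\theta(e))\,v(\nabla\theta'(e))},
\end{equation}
where the sum is over all the data on $F$. Since $j_e\equiv k_e\pmod 2$, $f_\Xi$ is a local function of $(\theta,\theta')$. It does not depend on $x$ or $M$.

\begin{lemma}\label{l.mom}
For every finite set $F$ of edges, every $1$-form $f$ and every $n\ge1$,
\begin{equation}\label{e.mom}
\E_M\Big[\exp\sum_{e\in F}(|j_e|+N_e)\Big]\le m^{-2}C^{|F|},\qquad \E_M[|(\b,f)|^n]^{1/n}\le C_n\|f\|_{\ell^2}.
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from \eqref{e.local} and Lemma~\ref{l.dup}, since $v$ is bounded away from $0$.

For $\Xi=e^{(k,f)}$, the numerator in \eqref{e.local} sums to $v(\nabla\theta-if)v(\nabla\theta'+if)$ on each edge. The function $|v(s-it)|^2$ is smooth and even in $t$, so $|v(s-it)|\le v(s)e^{Ct^2}$ for $|t|\le1$. Hence $\E_M[e^{(k,f)}]\le C$ when $\|f\|_{\ell^2}\le1$. Closed trails can be reversed without changing the weight. So $\b$ is the conditional expectation of $k$ given everything except the orientations of the closed trails, and Jensen's inequality gives the second bound.
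\end{proof}

We next use the two-colour form of the expansion, familiar from random wire models \cite{BU}. A \emph{boundary trail} is a trail with at least one end outside $\Lambda$. Give the colour $1$ to the boundary trails, and independent uniform colours in $\{1,2\}$ to the other trails. If there are $k_1$ and $k_2$ passes of the two colours at $y$, sample independently an angle $\vartheta_y$ with density proportional to $\cos^{2k_1}\vartheta\,\sin^{2k_2}\vartheta$. Set $X_y=\cos2\vartheta_y$. Its conditional mean is $(k_1-k_2)/(n_y+1)$.

\begin{lemma}\label{l.colour}
For every bounded function $F$,
\begin{equation}\label{e.colour}
\E_M[F(X)]=\big\langle O\,F\big((\cos(\theta_y-\theta'_y))_y\big)\big\rangle_M .
\end{equation}
Moreover, for fixed $x$,
\begin{equation}\label{e.decay}
\lim_{|y|\to\infty}\limsup_{M\to\infty}\E_M[h(y)]=0 .
\end{equation}
\end{lemma}

\begin{proof}
Forget the orientations. A closed trail, or a trail with both ends outside $\Lambda$, has two admissible orientations, and any other trail has one. The number of non-dangling arcs of a trail minus its number of passes equals $1$ if both ends are outside $\Lambda$, $-1$ for a trail from $0$ to $x$, and $0$ otherwise. An unoriented configuration thus has weight
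\begin{equation}\label{e.unor}
2^{\#\{\text{non-boundary trails}\}}\prod_ep(j_e,N_e)\prod_y\frac1{2^{n_y}n_y!}.
\end{equation}

On the right of \eqref{e.colour}, we have $\theta_y-\theta_y'=2\psi_y$. The symmetry $\psi\mapsto-\psi$ allows us to replace $e^{i(\psi_0-\psi_x)}$ by $\cos(\psi_0-\psi_x)$. Apply \eqref{e.dup}, and write each factor $\cos(\psi_y-\psi_z)$ as $\cos\psi_y\cos\psi_z+\sin\psi_y\sin\psi_z$. This colours the arcs. The arcs leaving $\Lambda$ get colour $1$, and the two dangling arcs get the same colour. Odd powers of $\cos\psi_y$ or $\sin\psi_y$ integrate to zero, while
\[
\int\cos^{2k_1}\psi\,\sin^{2k_2}\psi\,\frac{d\psi}{2\pi}=\frac{(2k_1-1)!!\,(2k_2-1)!!}{2^{k_1+k_2}(k_1+k_2)!}.
\]
The numerator counts the pairings at $y$ that respect the colours. Comparing with \eqref{e.unor} proves \eqref{e.colour}.

For $y\ne0,x$, let $\ell_y$ be the number of passes at $y$ of the trail ending at $x$. The same expansion gives
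\[
\big\langle e^{i(\phi_0-\phi_x)}\cos\psi_0\,\sin\psi_x\,\sin(\theta_y-\theta_y')\big\rangle_M=\alpha_M\,\E_M\Big[\frac{2^{-\indc_{0\to x}}\,\ell_y}{n_y+1}\Big].
\]
Indeed, the factor $2\sin\psi_y\cos\psi_y$ adds one half-arc of each colour at $y$. The one of colour $2$ must be joined to $x$. Gluing the two half-arcs produces a marked pass at $y$ of the trail ending at $x$. Before the gluing, the vertex factor at $y$ was smaller by $2(n_y+1)$, and a trail from $0$ to $x$ had no free colour.

The left side tends to $0$ as $M\to\infty$ and then $|y|\to\infty$, by tail triviality. Since $n_y$ is tight, $\P_M[\ell_y\ge1]$ tends to $0$ as well. This probability bounds $\E_M[h(y)]$.
\end{proof}

\section{Geometry of the open trails}\label{s.geom}

In the first three subsections, the estimates are uniform in $x$, and we write $\P^*[\cdot]=\limsup_{M\to\infty}\P_M[\cdot]$.

\subsection{Bad tiles}

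Partition $\Zd$ into cubic \emph{tiles} of side $K$. We identify the set of tiles with $\Zd$ and measure distances between tiles in the $\ell^\infty$ norm. For a tile $Q$, let $Q^*$ be the concentric cube of side $3K$. We call $Q$ \emph{good} if it meets $V$ and if the sum of $|j_e|+N_e$ over the edges meeting $Q^*$ is at most $K'$. Otherwise $Q$ is \emph{bad}.

\begin{lemma}\label{l.bad}
One can choose $K$ and $K'$ so that the following holds for all $\ell\geq1$. The $\P^*$-probability that a given tile starts a nearest-neighbour path of bad tiles of diameter at least $\ell$ is at most $Ce^{-\ell^c}$.
\end{lemma}

\begin{proof}
\textit{Step 1. Holes.} Let $f\ge0$ have finite support. If $V$ does not meet this support, then $(f,X)$ is symmetric given $\xi$, as one sees by exchanging the colours of the non-boundary trails. In that case $\E_M[e^{-(f,X)}\mid\xi]\ge1$. We apply \eqref{e.colour}, and then Proposition~\ref{p.GD} first in $\theta$ and next in $\theta'$. Using $G\ge0$, we get
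\[
\P^*[V\cap\operatorname{supp}f=\emptyset]\le m^{-2}\big\langle e^{-\sum_yf_yS_y\cdot S_y'}\big\rangle_{\mu\otimes\mu}\le m^{-2}\exp\Big(-m^2\sum_yf_y+C(f,G*f)\Big).
\]
Call a set of tiles \emph{sparse} if $\sum_{Q'\ne Q}\operatorname{dist}(Q,Q')^{2-d}\le3$ for each of its tiles $Q$. Take $f=\lambda K^{-d}$ on a sparse set of $k$ tiles, and $f=0$ elsewhere. Then $(f,G*f)\le C\lambda^2kK^{2-d}$. Choosing $\lambda=cK^{d-2}$, we find that $V$ misses all these tiles with probability at most $m^{-2}e^{-ckK^{d-2}}$.

By \eqref{e.mom}, the second condition in the definition of a good tile fails for $k$ given tiles with probability at most $m^{-2}e^{k(CK^d-cK')}$. Given $\ep>0$, we may therefore choose $K$ and then $K'$ so that a sparse set of $k$ tiles is entirely bad with probability at most $C\ep^k$.

\textit{Step 2. Extracting a sparse set.} A path of diameter $3^k$ contains two subpaths of diameter $3^{k-1}$ at mutual distance at least $3^{k-1}$. Starting from a path of diameter $3^n$, we obtain in this way a binary tree of subpaths. For each subpath of diameter $3^k$, record the cell of the grid $3^k\Zd$ that contains its first tile. Given the record of a parent, each child has at most $C$ possible records.

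The records of the leaves thus form a set of $2^n$ tiles of the path. This set belongs to a deterministic family of at most $C^{2^n}$ sets, and it is sparse because $\sum_{k\ge1}2^{k-1}3^{-(k-1)}=3$. For small $\ep$, a union bound gives a probability at most $Ce^{-2^n}$. We conclude by taking $3^n\le\ell<3^{n+1}$.
\end{proof}

\subsection{Local connectivity}

Let $U_s(y)$ be the event that $V$ meets $B_{s/2}(y)$ and that any two points of $V\cap B_s(y)$ are joined inside $B_{3s}(y)$ by a path of open arcs, ignoring orientations.

\begin{proposition}\label{p.conn}
If $B_{3s}(y)$ does not contain both $0$ and $x$, then $\P^*[U_s(y)^c]\le Ce^{-s^c}$.
\end{proposition}

\begin{proof}
We may assume that $s$ is large, and we set $\ell=\lfloor s^{1/4}\rfloor$. A \emph{strand} is a maximal piece of an open trail inside $B_{3s}(y)$. By assumption, every strand leaves this box at one of its ends at least.

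By Lemma~\ref{l.bad} and \eqref{e.mom}, outside an event of probability $Ce^{-s^c}$, the box contains no path of bad tiles of diameter $\ell$ and at most $s^{d+1}$ strands. Call $\xi$ \emph{regular} in that case. For regular $\xi$, the set $V$ meets $B_{s/2}(y)$. It remains to prove the connectivity.

\textit{Step 1. Resampling.} Toss an independent fair coin for each tile. Select $Q$ if $Q^*\subseteq B_{2s}(y)$, if its coin shows heads, and if the coins of all the other tiles within distance $2$ show tails. The selected cubes $Q^*$ are disjoint. Condition on the selection and on the following data:
\begin{itemize}
\item $j$ and the arcs, on the edges not contained in a selected cube;
\item the passes outside the selected cubes;
\item for each selected cube, the bijection induced by the trails from its entering arcs to its leaving arcs (dangling arcs included).
\end{itemize}
These data determine which entering arcs are open. By \eqref{e.weight}, the interiors of the selected cubes are conditionally independent. The law of each depends only on its bijection, on the data on its boundary edges, and on the positions of $0$ and $x$ if it contains them.

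Call a cube \emph{welded} if all its vertices are connected by open arcs inside it. If some entering arc is open, the cube is welded with positive conditional probability. To see this, take any admissible interior and add two opposite arcs on each edge of the cube. Pair the new arcs into a single cycle, and splice it into an open trail. The induced bijection is unchanged, and the weight is positive by Lemma~\ref{l.dup}.

A good tile has an open arc entering $Q^*$, and its boundary data range over a finite set, up to translation. For such data, the probability of being welded is therefore at least some $p_0>0$.

Mark each tile with probability $p_0$, independently of $\xi$ and of the coins. Call a tile \emph{active} if it is selected and marked. By resampling the interiors, we can construct $\xi'$ with law $\P_M$, with the same conditioned data as $\xi$, such that $Q^*$ is welded in $\xi'$ whenever $Q$ is active and good for $\xi$. The strands of $\xi$ and $\xi'$ are in bijection, and corresponding strands differ only inside the selected cubes.

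Say that two strands of $\xi$ are \emph{linked} if they both visit $Q^*$ for some active good tile $Q$. The corresponding strands of $\xi'$ are then connected by open arcs. It thus suffices to show that, with high probability, the links connect all the strands of $\xi$ that meet $B_{s+3K}(y)$. Given $\xi$, each tile with $Q^*\subseteq B_{2s}(y)$ is active with probability $p_1=2^{-5^d}p_0$, and these events are independent for tiles at mutual distance at least $5$.

\textit{Step 2. Contacts.} Fix a regular $\xi$. Choose $\ell^2$ concentric boxes of tiles between $B_{s+3K}(y)$ and $B_{3s/2}(y)$, with radii increasing by $\ell+10$ tiles from one to the next. For each such box $D$, add to $D$ the bad tiles joined to it by paths of bad tiles. Let $\Sigma(D)$ be the exterior boundary of the resulting set, namely the adjacent tiles that are connected to infinity in its complement.

The exterior boundary of a finite connected subset of $\Zd$ is connected for $\ell^\infty$ adjacency \cite{Timar}. So $\Sigma(D)$ is an $\ell^\infty$-connected set of good tiles within distance $\ell+1$ of $D$. It is visited by every strand that meets $D$.

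Suppose that a set $\mathcal C$ of strands and its complement both contain a strand meeting $D$. Every tile of $\Sigma(D)$ is visited by some strand. By connectedness, there are two equal or adjacent tiles of $\Sigma(D)$, one visited by $\mathcal C$ and the other by its complement. Hence there is $Q\in\Sigma(D)$ such that $Q^*$ is visited by both.

\textit{Step 3. Merging.} Group the boxes into $\ell$ layers of $\ell$ consecutive boxes, numbered from the outside in. Let $D_i$ be the smallest box of layer $i$, and let $D_0=B_{3s}(y)$. In round $i$, reveal the active tiles of the sets $\Sigma(D)$ of layer $i$, and merge the linked strands into classes. Let $\nu_i$ be the number of classes that meet $D_i$ after round $i$, so that $\nu_0\le s^{d+1}$.

Suppose that at least two classes meet $D_i$ before round $i$. By Step 2, each of them has a contact tile in each of the $\ell$ sets $\Sigma(D)$ of the layer. These tiles are active independently of each other and of the earlier rounds. Except with probability $s^{d+1}(1-p_1)^\ell$, each such class therefore merges with another class meeting $D_{i-1}$. In all cases, we get $\nu_i\le\max(1,\nu_{i-1}/2)$ outside an event of this probability. Since $2^\ell>s^{d+1}$, we have $\nu_\ell\le1$ with probability at least $1-Ce^{-s^c}$.
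\end{proof}

\subsection{The local limit}

Being open is not a local property of an arc. To obtain a local limit for $\omega$, we have to show that long closed trails carry no mass. We do this with an exponential moment argument, of the kind used for quantum loop models in \cite{Ue}.

\begin{proposition}\label{p.limit}
There is a stationary ergodic law $\P_\infty$, invariant under the symmetries of $\Zd$, with the following property. In every finite window, the law of $\tau_y\omega$ under $\P_M$ converges to $\P_\infty$ as $M\to\infty$ and then $\min(|y|,|y-x|)\to\infty$.
\end{proposition}

\begin{proof}
\textit{Step 1. The limit of $\xi$.} In this limit, \eqref{e.local} and tail triviality show that $\E_M[\Xi\circ\tau_y]\to\langle f_\Xi\rangle_{\mu\otimes\mu}$ for every bounded local $\Xi$. Given the arcs, the bijections are independent and uniform. So $\tau_y\xi$ has a local limit, which is invariant under the symmetries of $\Zd$. It is mixing, because $f_{\Xi\Xi'}=f_\Xi f_{\Xi'}$ for disjoint sets of edges. Let $\P_\infty$ be the law of the arcs lying on infinite trails in this limit. It is a factor of a mixing process, hence ergodic.

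\textit{Step 2. Long trails are open.} Let $(n_z+1)t_z$ be the number of passes of boundary trails at $z$. Let $(n_z+1)t^r_z$ be the number of passes at $z$ of trails that leave $B_r(z)$. Then $t_z\le t_z^r$ for large $M$. By \eqref{e.colour}, $\E_M[t_y]=\E_M[X_y]\to m^2$. The variable $t_y^r$ is local, so its mean has a limit $\bar t^{\,r}$. We claim that
\begin{equation}\label{e.nomass}
\limsup_{r\to\infty}\bar t^{\,r}\le m^2 .
\end{equation}

Let $Y=\sum_{z\in B_r(y)}X_z$ and $\lambda>0$. Consider the trails that visit some $z\in B_r(y)$ and leave $B_r(z)$. There are at most $r^{-1}\sum_{z\in B_{2r}(y)}n_z$ of them. Restrict to the event that they all have colour $1$. The other trails contribute a nonnegative amount to the conditional mean of $Y$, so Jensen's inequality gives
\[
\ln\E_M[e^{\lambda Y}]\ge\E_M\big[\ln\E_M[e^{\lambda Y}\mid\xi]\big]\ge\lambda\sum_{z\in B_r(y)}\E_M[t^r_z]-\frac{C|B_r|}{r}.
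\]

For an upper bound, we use \eqref{e.colour}. Let $z$ range over a sublattice of spacing $2\ell+2$, and condition on the spins outside the boxes $B_\ell(z)$. The variables $\cos(\theta_z-\theta'_z)$ are then independent, with means at most $m_\ell^2$ by \eqref{e.MMP}. Hoeffding's lemma, and H\"older's inequality over the sublattices, give
\[
\ln\E_M[e^{\lambda Y}]\le\ln m^{-2}+|B_r|(\lambda m_\ell^2+C_\ell\lambda^2).
\]
Letting $r\to\infty$, then $\lambda\to0$, then $\ell\to\infty$ proves \eqref{e.nomass}.

Thus the mean of $t^r_y-t_y$ is small when $r$ is large. Since $n_y$ is tight, with high probability every trail at $y$ that leaves $B_r(y)$ is open. Conversely, every open trail at $y$ leaves $B_r(y)$ once $y$ is far from $0$ and $x$. So $\omega$ is approximated by the same local functions of $\xi$ before and after the limit, which proves the proposition.
\end{proof}

\subsection{The environment in infinite volume}\label{ss.env}

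For each $x$, let $\P_x$ be a subsequential limit of the law of $(\omega,h)$ as $M\to\infty$. The properties \eqref{e.harm} and \eqref{e.decay}, the moment bounds on $\omega$ and $\b$ from \eqref{e.mom}, and Proposition~\ref{p.conn} all pass to the limit.

Let $\alpha=\lim\alpha_M=m^2+L(x)+T(x)$. Since $\Pi=\E_M[h(0)\mid\mathbf c]$, Proposition~\ref{p.moments} and Jensen's inequality give
\begin{equation}\label{e.reduction}
L(x)+T(x)=\alpha\,\E_x[h(0)],\qquad\frac\alpha2\,\E_x[h(0)]^2\le L(x)\le\frac\alpha2\,\E_x[h(0)^2].
\end{equation}

\subsubsection{The stream tensor}
By \eqref{e.mom}, the map $f\mapsto(\b,f)$ extends continuously from $\ell^2$ to every $L^n(\P_x)$. As $d\ge3$, we have $\nabla G\in\ell^2$. We may therefore define $\Psi=\di(G*\b)$ on plaquettes by convolving $\b$ with the kernel $\di G$. All the moments of $\Psi$ are bounded. Truncating the kernel approximates $\Psi$ in every $L^n$ by local functions of $\omega$, uniformly in $x$ and in the plaquette.

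A finitely supported $1$-form decomposes as $f=G*\di^*\di f+\nabla\varphi$, where $\di^*$ is the adjoint of $\di$ and $\varphi=-G*\dv f$. By cutting off $\varphi$, we see that $(\b,\nabla\varphi)=\varphi(x)-\varphi(0)$. Hence
\begin{equation}\label{e.stream}
(\b,f)=(\Psi,\di f)+(\sigma,f),\qquad\sigma=\nabla G(\cdot-x)-\nabla G .
\end{equation}

Let $\eta$ be finitely supported and let $u$ be arbitrary. Summation by parts, together with $\nabla(\eta u)=\bar\eta\nabla u+\bar u\nabla\eta$, gives
\[
(\eta,\mathcal Lu)=(\eta u)(x)-(\eta u)(0)-(\a\nabla u+\b\bar u,\nabla\eta).
\]
On the plaquette at $y$ spanned by $(e_i,e_k)$, one checks that $\di(\bar u\nabla\eta)=\tilde\nabla_iu\,\tilde\nabla_k\eta-\tilde\nabla_ku\,\tilde\nabla_i\eta$. Here $\tilde\nabla_i$ is the average of the gradient over the two edges of the plaquette parallel to $e_i$. Combining these identities, we get
\begin{equation}\label{e.ibp}
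(\eta,\mathcal Lu)=(\eta u)(x)-(\eta u)(0)-(\a\nabla u,\nabla\eta)-\sum_y\sum_{i\ne k}\Psi_{ik}\tilde\nabla_iu\,\tilde\nabla_k\eta-(\sigma,\bar u\nabla\eta).
\end{equation}

\subsubsection{The weight}
Let $s_*(y)=\lfloor\frac14\max(|y|_\infty,|y-x|_\infty)\rfloor$. Proposition~\ref{p.conn} applies to every $s\le s_*(y)$. The event that $U_{s_*(y)}(y)$ holds for all $y$ thus has probability at least $1-Ce^{-|x|^c}$. From now on, $|x|$ is large and \emph{we condition $\P_x$ on this event}. This changes the moments of $h(0)$ by $O(e^{-|x|^c})$. It preserves the moment bounds and, as $|x|\to\infty$, the local limit.

Let $w_0(y)$ be the least integer $r$ with the following two properties. First, $U_s(y)$ holds for some $4\le s\le r/3$. Second, $\omega$ and $|\Psi|$ are at most $r$ on the edges and plaquettes meeting $B_1(y)$. Set
\[
w(y)=\sup_z\big(w_0(z)-\tfrac12|y-z|_\infty\big).
\]
All the moments of $w(y)$ are bounded, uniformly in $x$ and $y$. Moreover, $w$ lies between $\frac12w(y)$ and $\frac32w(y)$ on $B_{w(y)}(y)$.

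Let $\pi(y)$ be the point of $V$ closest to $y$ in the $\ell^\infty$ norm. Ties are broken by auxiliary i.i.d.\ uniform labels, which we regard as part of $\omega$. Call a function $u$ \emph{extended} if $u=u\circ\pi$. By the definition of $U_s$, an extended function satisfies
\begin{equation}\label{e.ext}
\osc_{B_1(y)}u\le C\sum_{y'\in B_{w(y)}(y)}Du(y').
\end{equation}
We replace $h$ by $h\circ\pi$. This does not affect $h(0)$ or \eqref{e.harm}, and \eqref{e.decay} still gives $\E_x[h(y)]\to0$ as $|y|\to\infty$.

All these constructions also apply under $\P_\infty$, where they are stationary. There no conditioning is needed, $\sigma=0$, and the terms at $0$ and $x$ are absent.

\section{Asymptotics of the correlation functions}\label{s.hom}

\subsection{Regularity estimates}

Fix exponents
\[
\kappa_0=\frac{2d}{d-1}<\kappa<\frac{2d}{d-2},\qquad\frac1q=\frac1\kappa+\frac1d ,
\]
so that $1<q<2$. For boxes $B_r$ with a given centre, $\|u\|_{p,r}$ is the $\ell^p$ norm normalised by the volume, and $(u)_r$ is the average. We will use the Sobolev--Poincar\'e inequality $\|u-(u)_r\|_{\kappa,r}\le Cr\|\nabla u\|_{q,r}$. Set $\W=\|w^\gamma\|_{\gamma,2r}$, where $\gamma=\gamma(d)$ is large. The following deterministic statement is proved in Appendix~\ref{a.reg}.

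\begin{proposition}\label{p.reg}
Let $u$ be extended. Assume that $r\ge C$, $\W\le r$, $r/2\le s<s+\delta\le2r$ and $\delta\ge r^{1/3}$. Then
\begin{equation}\label{e.comp}
\|\nabla u\|_{q,s}\le C\W\|Du\|_{2,s+\delta}.
\end{equation}
If in addition $u\ge0$, $\mathcal Lu\ge0$ in $B_{2r}$ and $x\notin B_{2r}$, then
\begin{equation}\label{e.cacc}
\|\nabla u\|_{q,s}\le C\W^2\delta^{-1}\|u\|_{\kappa_0,s+\delta}.
\end{equation}
Finally, suppose that $0\le u\le1$, $\mathcal Lu\ge0$ in $B_{2r}$ and $x\notin B_{2r}$. Then, for any $r\ge1$ and any value of $\W$,
\begin{equation}\label{e.sup}
\max_{B_r}u\le C\W^C\big(\|u\|_{1,2r}+r^{-d}\big).
\end{equation}
\end{proposition}

Below, $\K$ denotes a random variable which may depend on the box and change from line to line. Its moments are all bounded, uniformly in $x$ and in the box.

\begin{proposition}\label{p.green}
For every box $B_r$ with $r\geq1$, we have $\|h\|_{1,r}\le\K r^{2-d}$. If $x\notin B_{4r}$, then
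\[
\max_{B_{2r}}h\le\K r^{2-d},\qquad\|\nabla h\|_{q,r}\le\K r^{1-d}.
\]
\end{proposition}

\begin{proof}
Let $u=h\wedge t$ with $t\le1$. The Sobolev--Poincar\'e inequality, \eqref{e.comp} and \eqref{e.harm} give
\[
\|u-(u)_r\|_{\kappa,r}\le C\W^dr^{1-d/2}\sqrt t .
\]
When $\W>r$ or $r\le C$, this bound holds trivially because $0\le u\le\sqrt t$. Apply it at all the scales $2^kr$ and sum. Since $(h)_{2^kr}\to0$ almost surely along a subsequence, we obtain $\|u\|_{\kappa,r}\le\K r^{1-d/2}\sqrt t$, with $\K$ independent of $t$.

The proportion of $B_r$ on which $h\ge t$ is thus at most $(\K^2r^{2-d}/t)^{\kappa/2}$. As $\kappa>2$, integrating in $t$ gives the first bound. The second follows from \eqref{e.sup}. The third follows from \eqref{e.cacc}, being again trivial when $\W>r$ or $r\le C$.
\end{proof}

\subsection{The effective conductivity}

In view of \eqref{e.ibp}, we define the flux of a $1$-form $g$ by
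\[
\Phi_k[g](y)=\a(y,y+e_k)\,g_k(y)+\sum_{i\ne k}\Psi_{ik}(y)\,\frac{g_i(y)+g_i(y+e_k)}2 .
\]
Let $\mathcal H$ be the vector space of stationary $1$-forms $g(\omega)$ in $L^q(\P_\infty)$ that are almost surely the gradient of an extended function $u$ with $\mathcal Lu=0$.

\begin{lemma}\label{l.eff}
There is $\Upsilon\in\R$ such that $\E_\infty[\Phi_k[g](0)]=\Upsilon\,\E_\infty[g_k(0)]$ for all $g\in\mathcal H$ and all $k$.
\end{lemma}

\begin{proof}
Let $g=\nabla u\in\mathcal H$ have mean zero. By the ergodic theorem, almost surely, $\W$ and $\|g\|_{q,2r}$ stay bounded as $r\to\infty$, and the rescaled field $g(r\,\cdot)$ tends weakly to $0$. Since $\kappa_0<\kappa$, the Rellich--Kondrachov theorem gives $r^{-1}\|u-(u)_{2r}\|_{\kappa_0,2r}\to0$. Applying \eqref{e.cacc} to the positive and negative parts of $u-(u)_{2r}$, we get $\|g\|_{q,r}\to0$. Hence $g=0$.

The mean flux is therefore a linear function of the mean of $g$, defined on a subspace of $\R^d$. This subspace and this function are both invariant under the symmetries of the cube. So the subspace is $\{0\}$ or $\R^d$, and the function is a multiple of the identity.
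\end{proof}

Let $R=|x|$. For a function $\zeta$ on $\R^d$, write $\zeta_R(y)=\zeta((y-x)/R)$. Set $g^R=R^{d-1}\nabla h$.

\begin{lemma}\label{l.twoscale}
For every $\zeta\in C_c^\infty(\R^d\setminus\{0\})$ and every $k$, the random variable
\[
Y_x=R^{-d}\sum_y\zeta_R(y)\big(\Phi_k[g^R]-\Upsilon g^R_k\big)(y)
\]
satisfies $\E_x|Y_x|\to0$ as $|x|\to\infty$.
\end{lemma}

\begin{proof}
Take any sequence of points $x$ tending to infinity, and let $\epsilon_x$ be the sign of $Y_x$. For a bounded local function $F$ of $\omega$, consider
\begin{equation}\label{e.functional}
R^{-d}\sum_y\zeta_R(y)\,\E_x\big[\epsilon_x\,g^R_i(y)F(\tau_y\omega)\big].
\end{equation}
Let $q'$ be the exponent conjugate to $q$. By H\"older's inequality and Propositions~\ref{p.green} and~\ref{p.limit}, the limit superior of the modulus of \eqref{e.functional} is at most $C_\zeta\|F\|_{L^{q'}(\P_\infty)}$. Along a subsequence, \eqref{e.functional} therefore converges for all $F$ to $\E_\infty[g_iF]$, for some $g_i\in L^q(\P_\infty)$. Extend $g$ to a stationary $1$-form.

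Since $\zeta$ is smooth, replacing $g_i^R(y)$ by $g_i^R(y+z)$ in \eqref{e.functional} replaces $g_i(0)$ by $g_i(z)$ in the limit. Consequently, $g$ inherits from $g^R$ every linear relation between finitely many values whose coefficients are bounded local functions of the environment.

The conditions defining $\mathcal H$ are of this form. This is clear for $\di g=0$. For $\mathcal Lu(y)=0$, restrict to an event on which $\omega$ is bounded near $y$. For $u(y)=u(\pi(y))$, restrict to an event on which $\pi(y)-y$ takes a given value. Hence $g\in\mathcal H$.

Finally, $\a$ and $\Psi$ are approximated in $L^{q'}$ by bounded local functions, uniformly in $x$ and $y$. It follows that
\[
\E_x|Y_x|=\E_x[\epsilon_xY_x]\longrightarrow\E_\infty[\Phi_k[g](0)-\Upsilon g_k(0)]=0 .\qedhere
\]
\end{proof}

\subsection{Convergence of the hitting probability}

\begin{proposition}\label{p.conv}
We have $\Upsilon>0$, and $\E_x\big[|h(0)/G(x)-1/\Upsilon|^2\big]\to0$ as $|x|\to\infty$.
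\end{proposition}

\begin{proof}
Let $u_R(z)=R^{d-2}h(x+\lfloor Rz\rfloor)$ for $z\in\R^d$.

\textit{Step 1. The limiting equation.} Let $\zeta\in C_c^\infty(\R^d)$ be constant near the origin. Apply \eqref{e.ibp} with $u=h$ and $\eta=\zeta_R$. By \eqref{e.harm},
\[
(\a\nabla h,\nabla\zeta_R)+\sum_y\sum_{i\ne k}\Psi_{ik}\tilde\nabla_ih\,\tilde\nabla_k\zeta_R=\zeta(0)-h(0)\zeta_R(0)-(\sigma,\bar h\nabla\zeta_R).
\]
By Proposition~\ref{p.green}, the last two terms are $O(R^{2-d})$ in $L^1(\P_x)$. By the same proposition, the left side equals $R^{-d}\sum_{y,k}(\partial_k\zeta)_R\,\Phi_k[g^R]$ up to an error $O(1/R)$ in $L^1(\P_x)$. Lemma~\ref{l.twoscale} and a summation by parts now give
\begin{equation}\label{e.weak}
\E_x\Big|\Upsilon\int u_R\,(-\Delta\zeta)-\zeta(0)\Big|\longrightarrow0 .
\end{equation}

\textit{Step 2. Identifying the limit.} Let $\varphi\in C_c^\infty(\R^d\setminus\{0\})$ and $\zeta=\Gamma*\varphi$. Modify $\zeta$ so that it equals $\zeta(0)$ on $\{|z|\le\ep\}$ and vanishes on $\{|z|\ge2/\ep\}$. With smooth cutoffs, this changes $\Delta\zeta$ by $O(1/\ep)$ on $\{|z|\le2\ep\}$ and by $O(\ep^d)$ on $\{1/\ep\le|z|\le2/\ep\}$, and nowhere else.

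By Proposition~\ref{p.green}, the mean of $\int_{|z|\le r}u_R$ is at most $Cr^2$ for $r\ge1/R$. So the modification costs $O(\ep)$ in \eqref{e.weak}. Letting $\ep\to0$, we obtain
\[
\Upsilon\int u_R\,\varphi\longrightarrow\int\Gamma\varphi\qquad\text{in }L^1(\P_x).
\]
Taking $\varphi\ge0$ shows that $\Upsilon>0$. The gradient bound of Proposition~\ref{p.green} makes the laws of $u_R$ tight in $L^1_{\mathrm{loc}}(\R^d\setminus\{0\})$. Hence $u_R\to\Gamma/\Upsilon$ in this space, in probability.

\textit{Step 3. The value at the origin.} Apply \eqref{e.sup} to the function $u=|h-\Gamma(x)/\Upsilon|$, in the box centred at $0$ with $r=\ep R$. By Step 2 and the smoothness of $\Gamma$,
\[
R^{d-2}\,|h(0)-\Gamma(x)/\Upsilon|\le\K\,(C\ep+o(1)),
\]
where $o(1)$ tends to $0$ in probability for fixed $\ep$. The moments of $\K$ are bounded independently of $\ep$. So the left side tends to $0$ in probability. It is bounded in every $L^n$ by Proposition~\ref{p.green}, and thus tends to $0$ in $L^2$. We conclude using $G(x)/\Gamma(x)\to1$.
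\end{proof}

\begin{proof}[Proof of \eqref{e.main}]
By Proposition~\ref{p.conv}, $\E_x[h(0)^n]=(1+o(1))(G(x)/\Upsilon)^n$ for $n=1,2$. The first identity in \eqref{e.reduction} shows that $\alpha\to m^2$. The two inequalities in \eqref{e.reduction} then give the asymptotics of $L$. Since $L=o(G)$, the first identity also gives those of $T$.
\end{proof}

\section{Proof of the lower bound at short distances}\label{s.lower}

Given \eqref{e.main}, the bounds \eqref{e.twosided} only require that $L(x)>0$ for each $x\ne0$. By Proposition~\ref{p.moments}, it is enough to bound $\P_M[0\to x]$ from below uniformly in $M$.

Fix a self-avoiding path from $0$ to $x$. The configurations with no dangling arcs and with $\dv j=0$ have total weight $Z^2$. The first bound of \eqref{e.mom} holds for them too, with the same proof. So there is $A=A(x)$ such that at least half of this weight comes from configurations with $|j_e|+N_e\le A$ on all the edges meeting the path.

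To such a configuration, add one unit of $j$ and one arc along each edge of the path. Pair the new arcs into a trail from $0$ to $x$. This map is injective, and by Lemma~\ref{l.dup} it multiplies the weight by at least some $c(x)>0$. Therefore $\P_M[0\to x]\ge c(x)/2$. The proof of Theorem~\ref{t.main} is complete. \qed

\appendix

\section{Proof of Gaussian domination}\label{a.GD}

\textit{Step 1. A deformation of the edge weight.} Let $\hat v(n)>0$ be the Fourier coefficients of $v$. In both models, $\hat v(n)/\hat v(n\pm1)\le Ce^{C|n|}$, and $\hat v$ decays faster than any exponential.

Consider the real Hilbert space of the $u\in\ell^2(\Z;\mathbb C)$ with $u(-n)=\overline{u(n)}$. The vectors $u_\theta(n)=\hat v(n)^{1/2}e^{in\theta}$ satisfy $(u_\theta,u_{\theta'})=v(\theta-\theta')$. For $g\in\R^2$, there is a tridiagonal matrix $A_g$, linear in $g$, such that $A_gu_\theta=(g\cdot S)u_\theta$, where $S=(\cos\theta,\sin\theta)$. Its entries in row $n$ are $O(|g|e^{C|n|})$.

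Let $J_g$ be the truncation of $A_g-A_g^*$ to the indices $|n|\le n_0$. This is a bounded antisymmetric operator, and $\|J_gu_\theta\|\le C|g|$ uniformly in $n_0$. Choose $n_0$, depending only on $|g|$, so that
\[
\big|(J_gu_\theta,u_{\theta'})-g\cdot(S-S')\,v(\theta-\theta')\big|\le|g|^2\qquad\text{for all }\theta,\theta'.
\]
Set $v_g(\theta,\theta')=(e^{J_g}u_\theta,u_{\theta'})$. The operator $e^{J_g}$ is orthogonal, and $v_{-g}(\theta,\theta')=v_g(\theta',\theta)$. Taylor's formula gives
\[
\big|((e^{J_g}-1-J_g)u_\theta,u_{\theta'})\big|\le\tfrac12\|J_gu_\theta\|\,\|J_gu_{\theta'}\|\le C|g|^2.
\]
Since $v$ is bounded away from $0$, there is $g_0>0$ such that
\begin{equation}\label{e.vg}
v_g(\theta,\theta')\ge v(\theta-\theta')\exp\big(g\cdot(S-S')-C|g|^2\big)\qquad\text{for }|g|\le g_0 .
\end{equation}

\textit{Step 2. Reflections.} We now follow \cite{FSS}. Work on a torus of even side, with an external field $\ep\sum_y\cos\theta_y$. For an $\R^2$-valued $1$-form $g$ with $|g_e|\le g_0$, let $Z(g)$ be the partition function with weight $v_{g_e}$ on the edge $e$.

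Cut the torus into two halves by a plane through midpoints of edges. Then $Z(g)$ is a matrix element of a tensor product of orthogonal operators, one for each cut edge. The Cauchy--Schwarz inequality gives $Z(g)^2\le Z(g^+)Z(g^-)$. Here $g^\pm$ agrees with $g$ on one half, is its reflection on the other half, and vanishes on the cut edges.

Among the forms with values in a given finite symmetric set containing $0$, take a maximiser of $Z$ with the fewest nonzero edges. If it had a nonzero edge, cutting through that edge would give a maximiser with fewer. Hence $Z(g)\le Z(0)$. With \eqref{e.vg}, this yields
\begin{equation}\label{e.GDgrad}
\Big\langle\exp\sum_eg_e\cdot\nabla S(e)\Big\rangle\le\exp\Big(C\sum_e|g_e|^2\Big).
\end{equation}
The restriction $|g_e|\le g_0$ can be dropped, since $g_e\cdot\nabla S(e)\le2|g_e|^2/g_0$ on the other edges.

\textit{Step 3. Infinite volume.} The pressure $\mathsf p(\ep)$ does not depend on the boundary conditions. Jensen's inequality under $\mu_M$ gives $\mathsf p(\ep)-\mathsf p(0)\ge\ep m$. By convexity, any infinite-volume limit of the torus measures with $\ep>0$ has magnetisation at least $m$. Letting $\ep\downarrow0$ along a subsequence, we obtain a translation invariant Gibbs measure with magnetisation at least $m$. By Lemma~\ref{l.state}, it equals $\mu$. So \eqref{e.GDgrad} holds for $\mu$ and all finitely supported $g$.

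Take $g=\nabla(\chi_n\,G*F)$, where $\chi_n$ is a smooth cutoff at scale $n$. Then $\sum_e|g_e|^2\to\sum_{y,z}G(y-z)F_y\cdot F_z$, and
\[
\sum_eg_e\cdot\nabla S(e)=\sum_y(F_y+\epsilon_{n,y})\cdot(S_y-\langle S_y\rangle),
\]
where $\epsilon_n=O(n^{-d})$ is supported in $B_{2n}(0)$. The contribution of $\epsilon_n$ is bounded, and it tends to $0$ in $L^2(\mu)$ by tail triviality. Letting $n\to\infty$ proves Proposition~\ref{p.GD}. \qed

\section{Proof of the regularity estimates}\label{a.reg}

We prove Proposition~\ref{p.reg}. If $\W\le r$ and $\gamma$ is large, then $\max_{B_{2r}}w\le Cr^{1/4}$, which is much smaller than $\delta$. We repeatedly use the fact that $w$ is comparable to $w(y)$ on $B_{w(y)}(y)$.

\textit{Step 1. Proof of \eqref{e.comp}.} By \eqref{e.ext},
\[
\sum_{B_s}|\nabla u|^q\le C\sum_{B_{s+\delta/2}}w^{dq}(Du)^q .
\]
Since $q<2$, H\"older's inequality gives $\|\nabla u\|_{q,s}\le C\W\|Du\|_{2,s+\delta/2}$, and hence \eqref{e.comp}.

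\textit{Step 2. Proof of \eqref{e.cacc}.} Let $0\le\chi\le1$ be a $C/\delta$-Lipschitz cutoff, equal to $1$ on $B_{s+\delta/2}$ and to $0$ outside $B_{s+3\delta/4}$. In $B_{2r}$, we have $(Du)^2\le\mathcal L(u^2)$. Apply \eqref{e.ibp} to $u^2$ with $\eta=\chi^2$. The term at $x$ vanishes and the term at $0$ is nonpositive. Writing $\osc_y$ for the oscillation on $B_1(y)$, we get
\[
\sum\chi^2(Du)^2\le C\sum_yw(y)\osc_y(u^2)\osc_y(\chi^2)+\frac C\delta\sum_{B_{s+\delta}}\hat\sigma\,u^2,
\]
where $\hat\sigma(y)$ is the maximum of $|\sigma|$ on the edges at $y$.

Let $u^*(y)$ be the maximum of $u$ on $B_{w(y)+1}(y)$. We have $\osc_y(u^2)\le2u^*(y)\osc_yu$. For every $y'\in B_{w(y)}(y)$, we also have
\[
\osc_y(\chi^2)\le\frac C\delta\Big(\chi(y')+\frac{w(y)}\delta\Big),\qquad Du(y')\le Cw(y)^{1/2}u^*(y).
\]
By \eqref{e.ext}, it follows that
\[
w(y)\osc_y(u^2)\osc_y(\chi^2)\le\frac{Cw(y)u^*(y)}\delta\sum_{y'\in B_{w(y)}(y)}\chi(y')Du(y')+\frac{Cw(y)^{d+3}u^*(y)^2}{\delta^2}.
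\]
Sum over the vertices $y$ at which the left side is nonzero. Use Young's inequality to absorb the terms in $\chi Du$, and bound $u^*(y)^2$ by the sum of $u^2$ over $B_{w(y)+1}(y)$. For some exponent $C(d)$, this gives
\[
\sum\chi^2(Du)^2\le\frac C{\delta^2}\sum_{B_{s+\delta}}\big(w^{C(d)}+r\hat\sigma\big)u^2 .
\]
Now $\sum_y\hat\sigma(y)^d\le C$, so $\|r\hat\sigma\|_{d,2r}\le C$. H\"older's inequality with exponents $d$ and $d/(d-1)=\kappa_0/2$ gives
\[
\|Du\|^2_{2,s+\delta/2}\le C\W\delta^{-2}\|u\|^2_{\kappa_0,s+\delta}.
\]
Together with Step 1, this proves \eqref{e.cacc}.

\textit{Step 3. Proof of \eqref{e.sup}.} The bound is trivial if $\W>r$ or $r\le C$, since $u\le1$. Otherwise, \eqref{e.cacc} and the Sobolev--Poincar\'e inequality give
\[
\|u\|_{\kappa,s}\le\frac{C\W^2r}\delta\,\|u\|_{\kappa_0,s+\delta}.
\]
For $p\ge1$, the power $u^p$ is again extended and satisfies $\mathcal L(u^p)\ge0$. Let $\delta\ge r^{1/2}$. Apply the last inequality successively with $p=(\kappa/\kappa_0)^{k-1}$ and width $\delta/(2k^2)$, for $k=1,2,\dots$, and stop when $p\ge\ln r$. This takes $O(\ln\ln r)$ steps, so all the widths exceed $r^{1/3}$. For such $p$, the normalised $\ell^p$ norm is comparable to the maximum. We obtain
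\[
\max_{B_s}u\le C\Big(\frac{\W r}\delta\Big)^C\|u\|_{\kappa_0,s+\delta}\le\frac12\max_{B_{s+\delta}}u+C\Big(\frac{\W r}\delta\Big)^{C}\|u\|_{1,2r}.
\]
The second inequality follows by interpolating between $\ell^1$ and $\ell^\infty$ and using Young's inequality.

Iterate this estimate from $s=r$, with $\delta=r/(2k^2)$ for $k\le\lceil d\log_2r\rceil$. The series $\sum_k2^{-k}k^{2C}$ converges, and the remainder is at most $r^{-d}$ because $u\le1$. This proves \eqref{e.sup}. \qed

{\small
\begin{thebibliography}{BFLLS}

\bibitem[AB]{BEST} T.~van Aardenne-Ehrenfest and N.~G. de Bruijn. Circuits and trees in oriented linear graphs. \emph{Simon Stevin} 28 (1951).

\bibitem[ADS]{ADS} S.~Andres, J.-D. Deuschel and M.~Slowik. Invariance principle for the random conductance model in a degenerate ergodic environment. \emph{Ann. Probab.} 43 (2015).

\bibitem[BO]{BO} T.~Balaban and M.~O'Carroll. Low temperature properties for correlation functions in classical $N$-vector spin models. \emph{Comm. Math. Phys.} 199 (1999).

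\bibitem[BU]{BU} C.~Benassi and D.~Ueltschi. Loop correlations in random wire models. \emph{Comm. Math. Phys.} 374 (2020).

\bibitem[BT]{BT} I.~Benjamini and V.~Tassion. Homogenization via sprinkling. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 53 (2017).

\bibitem[BMW]{BMW} A.~Bourgeat, A.~Mikeli\'c and S.~Wright. Stochastic two-scale convergence in the mean and applications. \emph{J. Reine Angew. Math.} 456 (1994).

\bibitem[BFL]{BFL} J.~Bricmont, J.-R. Fontaine and L.~J. Landau. On the uniqueness of the equilibrium state for plane rotators. \emph{Comm. Math. Phys.} 56 (1977).

\bibitem[BFLLS]{BFLLS} J.~Bricmont, J.-R. Fontaine, J.~L. Lebowitz, E.~H. Lieb and T.~Spencer. Lattice systems with a continuous symmetry III. \emph{Comm. Math. Phys.} 78 (1981).

\bibitem[DW1]{DW1} P.~Dario and W.~Wu. Massless phases for the Villain model in $d\ge3$. \emph{Ast\'erisque} 447 (2024).

\bibitem[DW2]{DW2} P.~Dario and W.~Wu. Parallel spin wave for the Villain model. arXiv:2507.04098 (2025).

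\bibitem[DN]{DN} F.~Dunlop and C.~M. Newman. Multicomponent field theories and classical rotators. \emph{Comm. Math. Phys.} 44 (1975).

\bibitem[EL]{vEL} D.~van Engelenburg and M.~Lis. An elementary proof of phase transition in the planar XY model. \emph{Comm. Math. Phys.} 399 (2023).

\bibitem[FSS]{FSS} J.~Fr\"ohlich, B.~Simon and T.~Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.} 50 (1976).

\bibitem[FS]{FS} J.~Fr\"ohlich and T.~Spencer. Massless phases and symmetry restoration in Abelian gauge theories and spin systems. \emph{Comm. Math. Phys.} 83 (1982).

\bibitem[Gi]{Gi} J.~Ginibre. General formulation of Griffiths' inequalities. \emph{Comm. Math. Phys.} 16 (1970).

\bibitem[Ha]{Han} X.~Han. Infrared bound for the $O(N)$ model with Villain-type interaction on the torus of dimension $d\ge3$. arXiv:2611.41598 (2026).

\bibitem[KT]{KT} G.~Kozma and B.~T\'oth. Central limit theorem for random walks in doubly stochastic random environment: $\mathcal H_{-1}$ suffices. \emph{Ann. Probab.} 45 (2017).

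\bibitem[MMP]{MMP} A.~Messager, S.~Miracle-Sol\'e and C.~Pfister. Correlation inequalities and uniqueness of the equilibrium state for the plane rotator ferromagnetic model. \emph{Comm. Math. Phys.} 58 (1978).

\bibitem[Ra]{Rath} B.~R\'ath. A short proof of the phase transition for the vacant set of random interlacements. \emph{Electron. Commun. Probab.} 20 (2015).

\bibitem[RS]{RS} O.~Regev and N.~Stephens-Davidowitz. An inequality for Gaussians on lattices. \emph{SIAM J. Discrete Math.} 31 (2017).

\bibitem[Ti]{Timar} \'A.~Tim\'ar. Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.} 141 (2013).

\bibitem[To]{Toth} B.~T\'oth. Central limit theorem for random walk in degenerate divergence-free random environment: $\mathcal H_{-1}$ reloaded with relaxed ellipticity. arXiv:2602.16479 (2026).

\bibitem[Ue]{Ue} D.~Ueltschi. Random loop representations for quantum spin systems. \emph{J. Math. Phys.} 54 (2013).

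\end{thebibliography}
}

\end{document}
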